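\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\D}{\mathcal D}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Lozenge tilings of polygons with holes:\\ the free field and the theta function}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study uniformly random lozenge tilings of a large polygon with any number of polygonal holes, in any position. When the filling fractions are fixed, we prove for every such domain that the height fluctuations converge to the Gaussian free field of the Kenyon--Okounkov complex structure. When they are free and the limit shape is non-degenerate, we prove that they follow an independent discrete Gaussian law, given by the period matrix of the spectral curve. The proof uses a local loop equation valid for arbitrary boundary conditions, and an exact bilinear identity whose monodromy determines the theta function.
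\end{abstract}

\section{Introduction}

Eynard \cite{Ey} wrote the generating function of lozenge tilings of a domain with holes as a chain of matrices. He conjectured that its large size behaviour is governed by the spectral curve of the limit shape, whose genus is the number of holes.

For the fluctuations this gives two predictions. If the filling fractions (the numbers of particles passing between the holes) are fixed, the fluctuations should be Gaussian, with the Bergman kernel of the curve as two-point function. This is the free field conjecture of Kenyon and Okounkov \cite{KO}. If the filling fractions are free, they should be distributed like the terms of the theta function of the curve, as in multi-cut matrix models \cite{BDE}. See \cite[Lectures 11, 12 and 24]{Go} for both conjectures.

Without holes, the free field is known for certain domains with no frozen region \cite{Ke} and for trapezoids \cite{Pe,BG}. Huang \cite{Hu} recently proved it for simply connected polygons with $3d$ sides and a connected liquid region. With holes, the known results require all holes to lie on one lattice line, on which the particles form an explicit log-gas. This covers the hexagon with a hole \cite{BoGG,BG} and the gluings of trapezoids of Borot, Gorin and Guionnet \cite{BGG}. For dominoes, discrete Gaussians have been obtained with Temperleyan boundaries \cite{Ni,CD} and in the periodic Aztec diamond \cite{BN}.

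Here we treat holes of any number, shape and position.

\subsection{Main results of this article}

Let $h$ be the height function, $n\in\mathbb Z^k$ the heights of the $k$ holes, and $L$ the liquid region.

\medskip\noindent{\bf Theorem \ref{thfixed}.} {\em For every polygon with holes and fixed filling fractions, $\sqrt\pi\,(h-\E h)$ converges to the Gaussian free field on $L$ with zero boundary conditions.}

\medskip
No genericity or connectivity is assumed there. Our main result concerns free filling fractions. It assumes that the limit shape is regular (Definition \ref{defreg}); in particular $L$ must separate the holes. Let $\omega_j$ be the harmonic measure of the boundary of $L$ around hole $j$, and $Q$ the matrix of Dirichlet products of the $\omega_j$. The period matrix of the spectral curve is $iQ/2$.

\medskip\noindent{\bf Theorem \ref{thfree}.} {\em For a uniform tiling of a regular polygon with holes, the law of $n$ is asymptotically
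$$\PP(n)\propto\exp\Big(-\frac\pi2\,(n-m_N)\cdot Q\,(n-m_N)\Big),\qquad n\in\mathbb Z^k,$$
for some $m_N\in\mathbb R^k$. The field $h-\E h$ is asymptotically the sum of $(n-\E n)\cdot\omega$ and an independent free field.}

\medskip\noindent{\bf Corollary.} {\em Let $Z_n$ be the number of tilings with filling fractions $n$. For $d\in\mathbb Z^k$ and $n-\E n$ bounded, $Z_{n+d}Z_{n-d}/Z_n^2\to e^{-\pi\,d\cdot Qd}$.}

\subsection{Method}

In section 3 we show that $h$ is very close to a smooth function on boxes of size $N^{2/3}$. Hexagons serve as barriers, as in \cite{LT}, and the iteration is an improvement of flatness in the manner of \cite{Sa}.

In section 4 we derive a loop equation in such a box. Its observable is that of Kerov \cite{Kr} and of the Nekrasov equations \cite{BoGG}, but no formula for the measure is needed: the unknown influences of the left and right boundaries enter only through their product. We combine it with the column resampling of Luby, Randall and Sinclair and of Wilson \cite{LRS,Wi}, whose gradient structure was used in \cite{LT}. This gives the free field (section 5) and the response to a change of $n$ (section 6).

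In section 7 we pass to the limit in a Pl\"ucker relation and obtain a degenerate Fay identity \cite{Fa} for the generating function of $n$. The idea that determinantal structure forces a discrete Gaussian appears, for Temperleyan cylinders, in \cite{CD}.

\section{The model}

\subsection{Tilings, particles and filling fractions}

The triangular lattice is $\mathbb Z^2=\{(t,x)\}$ with edges $(0,1),(1,0),(1,1)$, called directions $1,2,3$. A lozenge has type $i$ if it covers an edge of direction $i$. A tiling is encoded by an integer height function with
$$h(t,x)-h(t,x+1),\quad h(t+1,x)-h(t,x),\quad h(t,x)-h(t+1,x+1)\ \in\{0,1\}.$$
The vertical edge above $(t,x)$ carries a particle if the first difference is $1$, and a vacancy otherwise. The particles form non-intersecting paths with steps $0$ or $1$, which start and end on vertical sides.

Let $\D$ be a bounded domain whose boundary consists of disjoint simple polygons $\Gamma_0$ (the outer one) and $\Gamma_1,\dots,\Gamma_k$, with sides in the lattice directions. Let $\D_N$ be tileable lattice polygons with the same sequences of sides, whose vertices divided by $N$ converge to those of $\D$. We fix $h$ on $\Gamma_0$. It may be multivalued around the holes, but its monodromy is the same for all tilings, so differences of height functions are single valued. The filling fraction $n_j$ is the value of a fixed branch of $h$ at a fixed vertex of $\Gamma_j$.

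We write $\PP$ for the uniform measure and $\PP_n$ for $\PP$ conditioned on $n$. Put
$$\Phi(g)=N^{-2}\sum_v g(v/N)\,h(v).$$
To {\em tilt by $g$} means to weight the measure by $e^{\Phi(g)}$. An event holds with overwhelming probability (w.o.p.) if it fails with probability $O(N^{-C})$ for every $C$. For a vertex set $A$, $\partial A$ is the set of outside neighbours. Functions on $\D$ are evaluated at $v/N$ in lattice sums.

\subsection{Liquid region}

We use the variational principle \cite{CKP,Go}; see \cite{Ku} for holes. Under $\PP$, and under $\PP_n$ when $n/N$ converges, there is a limit shape $H$, the maximizer of the entropy. The event $\sup|h/N-H|>\epsilon$ has probability at most $e^{-c(\epsilon)N^2}$. Weights of size $e^{O(N)}$ do not change $H$.

The densities of the three lozenges are $\theta_i/\pi$, where $\theta_2=\pi H_t$, $\theta_3=-\pi(H_t+H_x)$ and $\theta_1=\pi-\theta_2-\theta_3$. The liquid region $L$ is the open set where $H$ is $C^1$ and all $\theta_i>0$; there $H$ is smooth. Let $p$ be the point of the upper half plane $\HH$ such that the triangle $(p,1,0)$ has angles $(\theta_1,\theta_2,\theta_3)$. Then $p_t+pp_x=0$ \cite{KO}.

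A function is called holomorphic on $L$ if $\phi_t+p\phi_x=0$. Examples are $p$ and $x-tp$. The corresponding Laplacian is
$$\Delta=\dv(\mathsf A\nabla),\qquad \mathsf A=\frac1{\im p}\begin{pmatrix}1&\re p\\ \re p&|p|^2\end{pmatrix}.$$
Let $G$ be its Dirichlet Green function, so that $\Delta Gg=-g$.

Define functions of the slope by
$$K_i=\frac{\sin\theta_j\,\sin\theta_l}{\pi\sin\theta_i},\qquad\{i,j,l\}=\{1,2,3\}.$$
Then $K_1=\im p/\pi$ and $K_1'\cdot\nabla u=(1-2\re p)u_t-|p|^2u_x$. It follows that
\begin{equation}\label{lap}
u_{tt}+u_{tx}-\big(K_1'(\nabla H)\cdot\nabla u\big)_x=\im p\;\Delta u,
\end{equation}
since both sides have the same second order part and annihilate holomorphic functions.

\subsection{Monotonicity}

Height functions with given boundary values are closed under $\min$ and $\max$. By the Holley and FKG inequalities, their (tilted) uniform law increases with the boundary values and with $g$, and increasing functions are positively correlated. Hence
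\begin{equation}\label{dom}
X+Y\text{ and }X-Y\text{ increasing}\quad\Longrightarrow\quad\Var Y\le\Var X.
\end{equation}
All constraints, including the boundary conditions, bound differences of heights. So FKG also holds for $h-h(w)$, for any vertex $w$. This gives
\begin{equation}\label{tri}
\Var\big(h(v)-h(v')\big)\le\Var\big(h(v)-h(w)\big)+\Var\big(h(w)-h(v')\big).
\end{equation}

\begin{lemma}\label{barrier}
Let $h,\tilde h$ be random height functions on $V\cup\partial V$. Suppose that each, given its values on $\partial V$, has the uniform law tilted by $g$. Let $f,f'$ be deterministic, with $f\le\tilde h\le f'$ with probability at least $1-\epsilon$. Then with probability at least $1-2\epsilon$, for all $A\subset V$ simultaneously, $h\le f$ on $\partial A$ implies $h\le f'$ on $A$. The same holds with all inequalities between functions reversed.
\end{lemma}

\begin{proof}
Let $C$ be the set of vertices joined to $\partial V$ by a path on which $h>f$. Let $U$ be the set of vertices of $V$ neither in $C$ nor adjacent to it. Then $h\le f$ on $\partial U$, and the event $U=U_0$ depends only on $h$ outside $U_0$. Given this event, $h$ is dominated on $U_0$ by $\tilde h$ conditioned on $\tilde h\ge f$ on $\partial U_0$. So $h\le f'$ on $U$ with probability at least $1-2\epsilon$. Finally, if $h\le f$ on $\partial A$, every vertex of $A$ with $h>f$ lies in $U$.
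\end{proof}

\subsection{Resampling one column}

Fix all boundary values, and let $S(t)$ be the sum of $h$ over the interior vertices of column $t$. For a vertical edge $e$ from $e^-=(t,x)$ to $e^+=(t,x+1)$ with an interior endpoint, put
$$\delta(e)=h(t-1,x)+h(t+1,x+1)-h(e^-)-h(e^+).$$
Condition on the other columns. If the first two terms differ, they determine the last two and $\delta(e)=0$. The remaining edges form {\em runs}: maximal stacks along which the common value of the first two terms decreases by one at each step. A run contains exactly one vacancy, with $\delta=1$ below it, $0$ on it and $-1$ above it. These vacancies are independent and uniform in their runs.

The only exception is a run that touches the boundary and has no vacancy. An edge is in such a run in two cases. Either the first two terms both take the lowest value allowed by the boundary vertex below, and $\delta=-1$. Or they both take the highest value allowed by the boundary vertex above, and $\delta=1$. Put $b(e)=\delta(e)$ in these cases and $b(e)=0$ otherwise. Then $b(e)$ is an increasing function of $h$.

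If $v$ lies between edges $i$ and $i+1$ of a run of $r$ edges with a vacancy, put $\tau_1(v)=i(r-i)/r$. Otherwise put $\tau_1(v)=0$. This is the conditional mean number of {\em towers} at $v$, that is, of ways to raise $h(v)$ by moving the vacancy. Averaging over the position of the vacancy gives
\begin{equation}\label{col}
\E[\delta(e)\mid\text{rest}]=\tau_1(e^+)-\tau_1(e^-)+b(e),\qquad
\Cov\big(h(v),S(t)\mid\text{rest}\big)=\tfrac12\tau_1(v)
\end{equation}
for $v$ in column $t$. By the second formula, a tilt by $g$ changes the conditional mean of $\sum_{\rm run}\delta(e)$ by
\begin{equation}\label{tilt}
-N^{-2}\sum_{v\in\rm run}\big(g+O(1/N)\big)\,\tau_1(v).
\end{equation}
The absolute changes for the individual edges add up to $O(N^{-2}\sum\tau_1)$.

We define $\tau_2,\tau_3$ by symmetry, and put $\kappa_i(v)=\E\tau_i(v)$.

\section{Zoom near a liquid point}

In sections 3 and 4 all boundary values are fixed, and the measure may be tilted by $g\in C_c(L)$. Put
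$$\ell=N^{2/3},\qquad M=N^{1/100}.$$
A {\em box} $B$ is a ball of radius $\ell$ for the graph distance, whose centre $v_0$ has $v_0/N$ in a fixed compact subset of $L$. All estimates are uniform in $B$ and for bounded $g$.

Lemma \ref{jets} provides an analytic family of limit shapes of hexagons, parametrized by the values of $(p,p_x)$ at $v_0/N$, near those of $H$. We call these functions, written in lattice units and with any additive constant, {\em reference shapes} $q$.

Call a quadratic polynomial $P$ harmonic if it is annihilated by $\Delta$ with coefficients frozen at $v_0$. The pair $(p,p_x)$ parametrizes the first and second derivatives of a limit shape at a point. So if $s\to0$ and $\epsilon/s^2\to0$, Taylor's formula gives, for each $q$ and harmonic $P$, a reference shape $q'$ whose parameter is within $O(\epsilon/s^2)$ of that of $q$ and such that
\begin{equation}\label{pert}
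(q'-q)(v_0+sN\zeta)=N\epsilon\,\big(P(\zeta)+o(1)\big)\qquad\text{for bounded }\zeta.
\end{equation}

\begin{proposition}\label{rigid}
(i) W.o.p.\ there is a reference shape $q$, depending only on $h|_{\partial B}$, with $|h-q|\le M$ on $\partial B$, and with $\nabla q=\nabla H+o(1)$, $N\nabla^2q=\nabla^2H+o(1)$ on $B$. Given such boundary values, $|h-q|\le\frac32M$ on $B$ w.o.p.

(ii) $\Var(h(v)-h(v'))\le CM^2$ for $v,v'\in B$.
\end{proposition}

\begin{proof}
(i) By Lemma \ref{hexagon}, the random tiling of a reference hexagon is w.o.p.\ within $O(\log^4N)$ of $q$ on a disc $V$ of radius $cN$ about $v_0$. This survives a tilt on $V$, whose density is at most $\exp(C\max|h-q|+C\log^4N)$. Apply Lemma \ref{barrier} to a net of polynomially many $q$. We find that w.o.p., for all $q$ and all $A\subset V$,
\begin{equation}\label{mp}
\max_A\,\pm(h-q)\le\max_{\partial A}\,\pm(h-q)+\log^5N.
\end{equation}

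We claim that there is $\vartheta\in(0,1)$ with the following property, for $N$ large and $s\ge N^{-1/3}$ small. Suppose that \eqref{mp} holds and $|h-q|\le Ns^{2.99}$ within distance $sN$ of $v_0$. Then $|h-q'|\le N(\vartheta s)^{2.99}$ within distance $\vartheta sN$, for some $q'$ whose parameter is within $Cs^{0.99}$ of that of $q$.

Take a sequence of counterexamples with $s\to0$ and convergent parameters. Consider $w_N=(h-q)/(Ns^{2.99})$, rescaled to the unit disc. By \eqref{pert} and \eqref{mp} it satisfies the hypothesis of Lemma \ref{serrin}. So a subsequence converges locally uniformly to a harmonic function $w$ with $|w|\le1$. Its quadratic Taylor polynomial $P$ satisfies $|w-P|\le C\vartheta^3\le\frac12\vartheta^{2.99}$ on the disc of radius $\vartheta$, if $\vartheta$ was chosen small. Now \eqref{pert} provides $q'$, a contradiction.

Since $h/N\to H$, the hypothesis of the claim holds w.o.p.\ at some scale $s_0(N)\to0$, with $q$ osculating $NH$. Iterate down to $s\asymp N^{-1/3}$. The final error is $O(N^{1/300})$ and the parameter has moved by $o(1)$. So a suitable $q$ exists, and we select one using only $h|_{\partial B}$. The last assertion is \eqref{mp} for the conditional law.

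(ii) On $B$, $q$ is within $O(\ell^3/N^2)=O(1)$ of a quadratic polynomial in $(v-v_0)/\ell$. Let $\Sigma$ be the sum of the variances of its five non-constant coefficients. These are linear combinations of the increments of the polynomial along a few fixed segments. Cut each segment into $m$ equal pieces. The increment of $h$ along a piece has variance at most $C(\Sigma/m^2+M^2)$. By \eqref{tri}, $\Sigma\le Cm(\Sigma/m^2+M^2)$. A large fixed $m$ gives $\Sigma\le CM^2$.
\end{proof}

\section{A local loop equation}

\subsection{Moving one particle}

Condition on boundary values $\eta$ on $\partial B$ as in Proposition \ref{rigid}(i). Until the end of section 4.2, $\theta_i,K_i,p$ refer to $\nabla q$.

Let $I$ be the part in $B\cup\partial B$ of a column $t$, and let $v=(t,x)$ be within $\ell/4$ of $v_0$. For a height profile $\sigma$ on $I$, let $Z^-(\sigma)$ and $Z^+(\sigma)$ be the weighted numbers of its extensions to the left and right parts of $B$. The tilt on $I$ is included in $Z^-$. The law of $\sigma$ is $Z^-Z^+/Z$. Interpolate $\sigma$ linearly and put $\rho=-\sigma'$, $\rho_0=-q_x$, and
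$$W(z)=\exp\int_I\frac{\rho(y)\,dy}{z-y}=\prod_{\text{particles }y}\frac{z-y}{z-y-1},\qquad
\mathcal H(x)=\mathrm{p.v.}\!\int_I\frac{\rho_0(y)\,dy}{x-y}.$$
Let $r^\pm(x)\ge0$ be the residue of $\pm W^{\pm1}$ at $x$. Each of $r^\pm$ has total mass $O(\ell)$. We have $r^+(x)>0$ exactly when $\sigma$ can be raised at $x$. The raised profile $\sigma^x$ then has $r^-(x)=1/r^+(x)$.

\begin{lemma}\label{ratio}
If $|\sigma-q|\le2M$ and $\sigma$ can be raised at $x$, then
$$Z^\pm(\sigma^x)=a_\pm\,r^+(x)\,Z^\pm(\sigma)\,\big(1+O(M/\ell)\big),\qquad a_\pm=e^{-\mathcal H(x)}\Big(\frac{\sin\theta_2}{\sin\theta_3}\Big)^{\pm1}.$$
\end{lemma}

\begin{proof}
By \eqref{mp} in a half box, the tilt changes the ratio by a factor $1+O(M\ell^2/N^2)=1+O(M/\ell)$. So we may drop it. We prove the upper bound for $Z^-$.

For a point $(t',y)$ write $s=(t-t')/\ell$ and $\xi=(y-x)/\ell$. The polynomial $P=C_1s+C_2(\xi^2-|p|^2s^2)-10$ is harmonic. For large $C_2$ and then $C_1$, it is at least $10$ on the left part of $\partial B$. It is at most $-5$ on the part $|\xi|\le c$ of $I$. By \eqref{pert} there is a reference shape $q'=q+M(P+o(1))$.

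By Lemma \ref{hexagon}, choose a profile $\sigma'$ on the whole column $t$ of its hexagon, within $M$ of $q'$, such that given $\sigma'$ the tiling is w.o.p.\ within $M$ of $q'$ on $B\cup\partial B$. Let $\hat\sigma=\max(\sigma,\sigma')$ on $I$ and $\hat\sigma=\sigma'$ elsewhere. This is a valid profile, equal to $\sigma$ for $|\xi|\le c$.

Let $\hat Z(\hat\sigma)$ count the path configurations from the left side of the hexagon to $\hat\sigma$. Since $\hat\sigma\ge\sigma'$, a uniform such configuration has values $\hat\eta\ge\eta$ on the left part of $\partial B$, w.o.p. For $\hat\eta\ge\eta$, the four functions theorem gives
$$Z^-_\eta(\sigma^x)\,Z^-_{\hat\eta}(\hat\sigma)\le Z^-_\eta(\sigma)\,Z^-_{\hat\eta}(\hat\sigma^x).$$
Multiply by the number of extensions of $\hat\eta$ outside $B$ and sum over $\hat\eta$. This gives
$$Z^-(\sigma^x)\le\big(1+O(1/N)\big)\,Z^-(\sigma)\,\hat Z(\hat\sigma^x)/\hat Z(\hat\sigma).$$

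Take coordinates in which the $a$ paths of the hexagon start from $0,\dots,a-1$ at time $0$. Then $\hat Z$ is proportional to $\prod_{i<j}(y_j-y_i)\big/\prod_iy_i!\,(t+a-1-y_i)!$, where $y_i$ are the particles of $\hat\sigma$. Hence, with $\hat\rho=-\hat\sigma'$,
$$\frac{\hat Z(\hat\sigma^x)}{\hat Z(\hat\sigma)}=r^+(x)\,\frac{t+a-x}{x}\,\exp\int_{|y-x|>c\ell}\frac{\hat\rho(y)-\rho(y)1_I(y)}{x-y}\,dy.$$
Integrating by parts, we may replace $\hat\sigma$ by $q'$ and $\sigma$ by $q$ at a cost $O(M/\ell)$. Adding the principal value over $|y-x|\le c\ell$ then costs $O(M/\ell)$ too. By \eqref{slope} for $q'$, the result is $r^+e^{-\mathcal H}|(1-p)/p|\,(1+O(M/\ell))$. Finally $|(1-p)/p|=\sin\theta_3/\sin\theta_2$.

For the lower bound use $-P$ and $\min$, and exchange the roles of $\sigma$ and $\sigma^x$. The case of $Z^+$ follows by a half turn.
\end{proof}

\subsection{The equation}

\begin{proposition}\label{loop}
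Let $\psi$ be supported within $\ell/4$ of $v_0$, with $|\nabla^j\psi|\le C_j\ell^{-j}$. Under the conditional law,
$$\sum_v\psi\,\kappa_i=\Lambda_i(q)+O(M^2),\qquad
\Lambda_i(q)=\sum_v\psi\,K_i(\nabla q)-\sum_v(\E h-q)\dv\big(\psi\,K_i'(\nabla q)\big).$$
\end{proposition}

\begin{proof}
{\em Step 1.} Up to errors smaller than any power of $N$,
\begin{equation}\label{towers}
\kappa_2(v)=\frac1Z\sum_\sigma Z^-(\sigma^x)Z^+(\sigma),\qquad
\kappa_3(v)=\frac1Z\sum_\sigma Z^-(\sigma)Z^+(\sigma^x),
\end{equation}
where $\sigma$ runs over the profiles of Lemma \ref{ratio}. With a tilt there are also harmless factors $1+O(M/N^2)$.

Indeed, the first sum counts fillings in which the height along the horizontal line drops by one at $v$, while all other rules hold. Lower the maximal horizontal segment that ends at $v$ and carries the upper value. The result is a height function with a marked horizontal tower at $v$, and the operation is invertible.

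If $|h-q|\le3M$ on $B$, horizontal segments of constant height have length $O(M)$. The other configurations are negligible, since each is counted polynomially many times. This includes fillings whose segment reaches $\partial B$: for those, raise the corresponding segment to the right of $v$ instead. Both segments cannot reach $\partial B$, because $\eta$ is non-decreasing in $t$. The second formula is symmetric.

{\em Step 2.} By Lemma \ref{ratio},
$$\frac1Z\sum_\sigma\frac{\big(Z^-(\sigma^x)-a_-r^+Z^-(\sigma)\big)\big(Z^+(\sigma^x)-a_+r^+Z^+(\sigma)\big)}{r^+}=O(M^2/\ell^2)\,\E r^+(x).$$
The left side is $\E r^-+a_-a_+\E r^+-a_+\kappa_2-a_-\kappa_3$. Multiplying by $\pi e^{\mathcal H}/\sin\theta_1$, we get
\begin{equation}\label{pointwise}
\frac{\kappa_2}{K_2}+\frac{\kappa_3}{K_3}=\frac\pi{\sin\theta_1}\,\E\big[e^{-\mathcal H}r^++e^{\mathcal H}r^-\big]+O(M^2/\ell^2)\,\E r^+.
\end{equation}

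{\em Step 3.} Write $W=W_0e^{X}$, where $W_0$ is defined with $\rho_0$ in place of $\rho$. Above the support of $\psi$, $W_0^{\pm1}$ is bounded and $X=O(M/|\im z|)$. So $W^{\pm1}-W_0^{\pm1}(1\pm X)$ is $O(M^2/|\im z|^2)$ for $|\im z|\ge M$, and $O(\ell/|\im z|)$ for $|\im z|\le M$.

A test function $f$ with the support and smoothness of $\psi$ has an almost analytic extension $\tilde f$, supported in $|\im z|\le\ell$, with $\bar\partial\tilde f=O(|\im z|^2/\ell^3)$. Integrating the above difference against $\bar\partial\tilde f$ gives $O(M^2/\ell)$. With this error we may therefore replace $r^\pm$, tested against $f$, by
$$\mp\frac1\pi\im\big[W_0^{\pm1}(1\pm X)\big](x+i0)
=\frac{e^{\pm\mathcal H}}\pi\Big[(1\pm\re X)\sin\pi\rho_0+\pi(\rho-\rho_0)\cos\pi\rho_0\Big].$$
The non-local terms $\re X$ cancel in \eqref{pointwise}. Let $\dot\theta_i$ be the variation of $\theta_i$ when $q$ is replaced by $\E h$; for instance $\dot\theta_1=\pi\,\partial_x(\E h-q)$. Summing over the columns, we obtain
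\begin{equation}\label{three}
\frac{\kappa_2}{K_2}+\frac{\kappa_3}{K_3}=2+2\dot\theta_1\cot\theta_1,
\end{equation}
with an error $O(M^2)$ when tested against any function like $\psi$. The derivative in $\dot\theta_1$ is put on the test function. Replacing the integral in $x$ by a lattice sum then costs $O(M)$.

{\em Step 4.} By the symmetry of the lattice, \eqref{three} holds for all permutations of the indices. Solving the three equations gives
$$\kappa_1/K_1=1+\dot\theta_2\cot\theta_2+\dot\theta_3\cot\theta_3-\dot\theta_1\cot\theta_1,$$
and similarly for $\kappa_2,\kappa_3$. This says that $\kappa_i=K_i+K_i'\cdot\nabla(\E h-q)$.
\end{proof}

\subsection{Linear response}

We now remove the conditioning. A partition of unity with $O(N^{2/3})$ boxes gives first
\begin{equation}\label{zeroth}
N^{-2}\sum\phi\,\kappa_i\longrightarrow\iint\phi\,K_i(\nabla H),\qquad\phi\in C_c^\infty(L).
\end{equation}

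\begin{proposition}\label{response}
Consider two measures with fixed boundary values and the same limit shape. The first is untilted and the second, marked by a prime, is tilted by $g$. Let $u=\E'h-\E h$. Assume that $\sum|u|=O(N^2)$ and that $u$ oscillates by $O(M)$ on each box. Then for $\phi,f\in C_c^\infty(L)$,
\begin{gather}
N^{-1}\sum\phi\,(\kappa_1'-\kappa_1)=-N^{-2}\sum u\,\dv\big(\phi K_1'(\nabla H)\big)+o(1),\label{dk}\\
N^{-2}\sum u\,\Delta f\longrightarrow-\frac1\pi\iint fg.\label{poisson}
\end{gather}
\end{proposition}

\begin{proof}
Let $\bar q$ be $\E h$ smoothed by an even mollifier of radius $\ell/10$. Let $\|\cdot\|$ be the supremum of $\ell|\nabla\cdot|+\ell^2|\nabla^2\cdot|$ within $\ell/4$ of the centre of a box. On the box, $h$ is within $O(M)$ of a quadratic polynomial whose non-constant coefficients have variance $O(M^2)$. Their means under the two measures differ by $O(M)$. Hence $\|q-\bar q\|^2$ has mean $O(M^2)$ under both measures. Since $NM/\ell^2\to0$, also $\nabla\bar q=\nabla H+o(1)$ and $N\nabla^2\bar q=\nabla^2H+o(1)$.

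Lattice sums of divergences of smooth compactly supported fields are negligible, by Poisson summation. So Taylor's formula for $K_1$ gives
$$\Lambda_1(q)-\Lambda_1(\bar q)=O\big(\|q-\bar q\|^2+M\|q-\bar q\|\big).$$
Thus Proposition \ref{loop} holds for both unconditioned measures with the same deterministic $\bar q$. Subtract the two, and sum over a partition of unity. The total error is $O(N^{2/3}M^2)=o(N)$. This proves \eqref{dk}.

Next take $\psi\in C^\infty_c(L)$. Multiply the first formula of \eqref{col} by $\psi$ at the midpoint of $e$, and sum by parts. W.o.p.\ the runs meeting its support have length $O(M)$, so $b$ does not contribute. Using \eqref{tilt}, the difference between the two measures is
$$N^{-2}\sum u\,(\psi_{tt}+\psi_{tx})=-N^{-1}\sum\psi_x\,(\kappa_1'-\kappa_1)-N^{-2}\sum\psi g\,\kappa_1'+o(1).$$
By \eqref{dk}, \eqref{zeroth} and the adjoint of \eqref{lap}, this is \eqref{poisson} with $f=\psi\im p$.
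\end{proof}

\section{Fixed filling fractions}

\begin{theorem}\label{thfixed}
Let $\D$ be any polygon with holes, and let $n/N$ converge along possible values of $n$. Under $\PP_n$, the variables $\Phi(g)-\E_n\Phi(g)$, $g\in C^\infty_c(L)$, converge in law and in moments to the centred Gaussian field with covariance $\frac1\pi\iint g_1\,Gg_2$.

The same holds for a trapezoid $0\le t\le T$, $0\le x\le a+t$, with prescribed convergent profiles on its last column.
\end{theorem}

\begin{proof}
{\em Step 1: the response to a tilt.} Let $u_g$ be the change of $\E_nh$ under the tilt by $g$. For $g\ge0$ we have $u_g\ge0$. Put $U(t)=\sum_xu_g(t,x)$. Sum \eqref{col} over a column: the $\tau_1$ telescope, and $b$ is increasing. With \eqref{tilt} this gives, up to a negligible error,
$$U(t+1)+U(t-1)-2U(t)\ge-CN^{-2}\sum_x\kappa_1'(t,x),$$
where the sum is restricted to a compact subset of $L$. By \eqref{zeroth} the right sides add up to $O(1)$. Since $U$ vanishes at the extreme times, $U=O(N)$, so $\sum|u_g|=O(N^2)$. The same holds for $g\le0$, and then for all $g$ by monotonicity.

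The derivative in $s$ of $\log\E_ne^{s(\Phi(g)-\E_n\Phi(g))}$ is $N^{-2}\sum gu_{sg}$. So all exponential moments are bounded. Likewise $\int_0^1\Var_{sg}\Phi(g)\,ds=N^{-2}\sum gu_g=O(1)$, where the subscript denotes the tilt. For $v,v'$ in one box, Proposition \ref{rigid}(ii) now gives
$$u_g(v)-u_g(v')=\int_0^1\Cov_{sg}\big(h(v)-h(v'),\Phi(g)\big)\,ds=O(M).$$
Hence \eqref{poisson} holds for $u_g$.

Taking $g=-s\Delta f$ shows that the centred $\Phi(\Delta f)$ is asymptotically Gaussian. Differentiating at zero tilt, which the exponential moments allow, gives
\begin{equation}\label{cov}
\Cov\big(\Phi(\Delta f),\Phi(g)\big)\longrightarrow-\frac1\pi\iint fg.
\end{equation}

{\em Step 2: a bound on the covariance.} Fix $v$ in column $t_0$, and let $V(t)=\Cov(h(v),S(t))$. By FKG, $h(v)$ is positively correlated with all heights and all $b(e)$. So \eqref{col} gives
$$V(t+1)+V(t-1)-2V(t)\ge-\kappa_1(v)\,1_{t=t_0}.$$
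Therefore $V\le\kappa_1(v)\min(t_0-t_{\min},t_{\max}-t_0)$.

Let $g\ge0$, and let $\gamma$ be a weak limit on $L$ of $\Cov(h(\cdot),\Phi(g))$. By \eqref{cov}, $\Delta\gamma=-g/\pi$. By the last bound in the three directions and \eqref{zeroth},
$$0\le\gamma\le C\min_iK_i\le C\min_i\sin\theta_i,$$
where we used $\pi^2K_jK_l=\sin^2\theta_i$. For the trapezoid we also have $\gamma\le C(T-t)K_1$. Together with $\gamma\le CK_2$ this gives $\gamma^2\le C(T-t)$.

{\em Step 3: boundary values.} By De Silva and Savin \cite{DS}, $\min_i\theta_i$ is continuous in the interior of any domain in which $H$ maximizes the entropy. This also applies at a point of an open side. Indeed, extend $H$ across the side by an affine function of extreme slope. The slope along the side is extremal, so every competitor in a small disc centred on the side agrees with $H$ on the diameter. The extension is thus a maximizer in the disc.

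So $\gamma\to0$ on $\partial L$, except possibly at the vertices $(t_w,x_w)$ of the polygon. For each vertex, the function $(x-x_w-(t-t_w)p)/(p+i)$ is holomorphic, bounded and non-zero on $L$, and tends to $0$ at the vertex. Minus the logarithm of its modulus is a Phragm\'en--Lindel\"of barrier there. The harmonic function $\gamma-Gg/\pi$ lies between $0$ and $\gamma$, by minimality of the Green function. It therefore vanishes, and the covariances converge as stated.

Finally, approximate $Gg$ by $f\in C_c^\infty(L)$ in the Dirichlet norm. Then $\Phi(g)+\Phi(\Delta f)$ has small limiting variance, so $\Phi(g)$ is asymptotically Gaussian.
\end{proof}

\section{Changing one filling fraction}

From now on $H$ is the limit shape of $\PP$, and $n^*$ is the limit of $n/N$.

\begin{definition}\label{defreg}
The polygon is {\em regular} if the following hold.
\begin{itemize}
\item[(a)] $L$ is connected, and its complement in the plane has exactly $k+1$ components $F_j\supset\Gamma_j$, $j=0,\dots,k$.
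\item[(b)] The map $p:L\to\HH$ is proper, and finitely many segments cut $\D\setminus\overline L$ into facets, each occupied by one type of lozenge.
\item[(c)] $L$ accumulates at an interior point of some side of $\Gamma_0$ lying between two $120^\circ$ corners.
\end{itemize}
\end{definition}

These are conditions on the limit shape only. Condition (b) is the usual algebraic picture \cite{KO,ADPZ}. Some condition like (a) is needed, since the height of a hole can be forced.

By (a) and (b), $p$ is a finite branched covering, and $L$ is the interior of a compact surface with $k+1$ boundary circles. The functions $p$ and $x-tp$ are real on these circles, and extend meromorphically to the double by reflection. This double is the spectral curve, of genus $k$. The coordinates $t=-\im(x-tp)/\im p$ and $x$ extend analytically to the boundary circles, and $t$ is constant on no arc. The arctic curve $\partial L$ is algebraic, with tangent of slope $p$.

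Let $\omega_j$ be harmonic on $L$, equal to $1$ on the circle bounding $F_j$ and to $0$ on the others. Put
$$Q_{ij}=\iint_L\nabla\omega_i\cdot\mathsf A\nabla\omega_j,\qquad 1\le i,j\le k.$$
This matrix is positive definite.

In this section $n$ is any sequence of possible values with $n/N\to n^*$. Then $n\pm e_j$ is possible too. To see it for $n+e_j$, take a typical $h$ and an annulus in $L$ around $F_j$. Take $\chi$ smooth, equal to $1$ on its inner edge and $-1$ on its outer edge. For small $\epsilon$, the median of $h$, $\lfloor N(H+\epsilon\chi)\rfloor$ and $h+1$ interpolates between $h+1$ inside and $h$ outside.

\subsection{The facets do not move}

\begin{lemma}\label{frozen}
Outside finitely many lines, every point of a facet of type $1$ has a neighbourhood which w.o.p.\ meets no path.
\end{lemma}

\begin{proof}
For a rational segment of slope in $(0,1)$ and a rational $\epsilon>0$, Lemma \ref{thin} gives $\nu>0$ and a hexagon whose $m=\lfloor\nu N\rfloor$ rescaled paths stay within $\epsilon/2$ of the segment. Apply Lemma \ref{barrier} to these hexagons, with all additive constants, taking for $V$ the interior vertices of a rational rectangle. A diagonal argument gives events of overwhelming probability on which $h/N\to H$ and each of these conclusions holds for large $N$.

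Call a {\em trajectory} any limit of rescaled paths taken from these events. $H$ is constant along a trajectory. It suffices to show that inside the facet all trajectories lie on finitely many lines.

{\em A trajectory is concave wherever the region just above it lies in the facet.} Suppose instead that it dips $5\epsilon$ below a short chord. Let $j$ be the value of $h$ just under the path. Let $A$ consist of the vertices in the time range of the chord that lie above the path and below $\text{chord}+\epsilon$. Use a hexagon along $\text{chord}-2\epsilon$, and
$$f=j-m+m\,1\{x\le\text{chord}-\epsilon\},\qquad f'=j-m+m\,1\{x\le\text{chord}-3\epsilon\}.$$
We have $h\ge f$ on $\partial A$, because $h\ge j$ under the path and $h\ge j-o(N)$ on the rest of $\partial A$. So $h\ge f'$ on $A$. This contradicts $h<j$ on $A$.

Similarly, a trajectory is convex wherever the region just below it lies in the facet. In particular trajectories are straight inside the facet.

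Apart from finitely many special points, the boundary of the facet is locally a smooth graph over $t$. At such a point no path ends, and on the other side lies either the exterior of $\D$ or a region with $H_x<0$. A trajectory reaching the point must therefore continue on the side of the facet. By the concavity or convexity above, it cannot arrive transversally. So each end of a maximal straight piece is a special point or a point of tangency to the arctic curve. Only finitely many lines have two such points.
\end{proof}

\subsection{Harmonic measures}

\begin{proposition}\label{shift}
$\E_{n+e_i}h-\E_nh\to\omega_i$ weakly on $L$.
\end{proposition}

\begin{proof}
Let $h,h'$ have boundary values which agree on $\Gamma_j$, with $h'-h\in\{0,1\}$ on each other component. Then $0\le\E h'-\E h\le1$. Let $u$ be a weak limit of this difference on $\D$. It is harmonic on $L$ by \eqref{poisson}. We show that its boundary values vanish on the circle bounding $F_j$. The proposition follows by applying this to $(\PP_n,\PP_{n+e_i})$ for $j\ne i$, and to $(\PP_{n+e_i},\ \PP_n\text{ raised by }1)$ for $j=i$.

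{\em Step 1: $u=0$ on $F_j\cap\D$.} Let $\mathcal C\subset L$ be a closed curve separating $F_j$ from the other components, and let $r=\lfloor\epsilon N\rfloor$ with $\epsilon$ small. Put $\tilde h(t,x)=h(t,x-r)$. Let $A$ be the set of $(t,x)$ on the side of $F_j$ such that the vertical segment from $(t,x-r)$ to $(t,x)$ consists of interior vertices.

Let $v\in\partial A$. If its segment contains a vertex $w$ of $\Gamma_j$, then $h'(v)\le h'(w)=h(w)\le\tilde h(v)$. Otherwise $v$ is next to $\mathcal C$, where w.o.p.\ $\tilde h-h'\ge c\epsilon N$. By monotonicity $\E h'\le\E\tilde h+o(1)$ on $A$. At almost every point of a facet of type $1$, Lemma \ref{frozen} gives $\E\tilde h=\E h+o(1)$ for small $\epsilon$. So $u=0$ there. The other types are symmetric.

{\em Step 2.} Let $\psi=\psi_0(t)\chi(t,x)\ge0$ be smooth, with $\chi=1$ near $F_j$ and $\chi=0$ near the other components. Let $\psi_0$ vanish near the finitely many times at which $p$ has a pole on a boundary circle. Then $\psi_x$ has compact support in $L$.

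Sum \eqref{col} against $\psi$ for $h'$ and for $h$, and subtract. The terms $b(e)$ have a favourable sign, and so do the terms missing from the summation by parts at $\partial\D_N$. Thus
$$N^{-2}\sum(\E h'-\E h)(\psi_{tt}+\psi_{tx})+N^{-1}\sum\psi_x(\kappa_1'-\kappa_1)\ge-o(1).$$
By Step 1, \eqref{dk} and \eqref{lap}, this becomes $\iint_Lu\,\Delta(\psi\im p)\ge0$.

The function $\psi\im p$ is smooth on the closed surface and vanishes on its boundary. By Green's formula the integral equals $-\oint u\,\psi\,|\partial_{\rm n}\im p|$. Here $u\ge0$ and the normal derivative does not vanish. Hence $u=0$ almost everywhere on the circle.
\end{proof}

\section{Free filling fractions}

\begin{theorem}\label{thfree}
Let $\D$ be regular. There are $m_N\in\mathbb R^k$ such that the total variation distance between the law of $n$ under $\PP$ and the law on $\mathbb Z^k$ proportional to
$$\exp\Big(-\frac\pi2\,(n-m_N)\cdot Q\,(n-m_N)\Big)$$
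tends to $0$. The field $h-\E h-(n-\E n)\cdot\omega$, tested against $C_c^\infty(L)$, converges in law to the Gaussian field with covariance $G/\pi$. It is asymptotically independent of $n$.
\end{theorem}

By condition (c), after a lattice symmetry and a translation, $\D$ contains a small trapezoid $0\le t\le T$, $0\le x\le a+t$, with three sides on $\Gamma_0$, which meets $L$. By appendix \ref{apptrap}, $z=x+(T-t)p$ maps its liquid part conformally onto $\HH$. We regard $\HH$ as a subset of $L$ in this way.

Let $\sigma$ be the profile on the last column $m=\lfloor TN\rfloor$ of the trapezoid. It has $m$ vacancies, at positions $Ny_1<\dots<Ny_m$. Put
$$\Pi(z)=\prod_j(z-y_j),\qquad Y(z)=-\frac1\pi\sum_j\arg(z-y_j),\quad z\in\HH.$$
For $\lambda\in\mathbb R^k$, let $\PP^\lambda$ be $\PP$ weighted by $e^{\lambda\cdot n}$.

\subsection{An exact identity}

The following is a case of the determinantal identities for ratios of characteristic polynomials (compare \cite{BOS}). For complex variables, $\Var X=\E|X-\E X|^2$.

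\begin{lemma}\label{toda}
$\big|\E^\lambda e^{2\pi iY(z)}\big|^2+16\pi^2(\im z)^2\Var^\lambda\partial_zY(z)=1$.
\end{lemma}

\begin{proof}
The number of tilings of the trapezoid is proportional to the Vandermonde determinant $\mathsf V(y)$. The rest of the domain is a planar bipartite graph with the column on its outer face. The weight $e^{\lambda\cdot n}$ is a product of edge weights in it. By Kasteleyn's theorem with boundary \cite{Sp}, its weighted count is a minor $\det\phi_i(y_j)$.

Fix $w=\bar z$ and $w'=z$, and put
$$[\alpha\beta]=(\alpha-\beta)\,\E^\lambda\frac{\Pi(\alpha)\Pi(\beta)}{\Pi(w)\Pi(w')}.$$
Up to sign, $(\alpha-\beta)\Pi(\alpha)\Pi(\beta)\mathsf V(y)=\mathsf V(y,\alpha,\beta)$. So by Cauchy--Binet, $[\alpha\beta]$ is a determinant with $m$ fixed rows and two rows of powers of $\alpha$ and of $\beta$. Hence
$$[\alpha\beta][ww']-[\alpha w][\beta w']+[\alpha w'][\beta w]=0.$$
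Apply $\partial_\alpha\partial_\beta$ at $\alpha=z$, $\beta=\bar z$. The result is
$$\big|\E^\lambda[\Pi(z)/\Pi(\bar z)]\big|^2+4(\im z)^2\Var^\lambda(\Pi'/\Pi)(z)=1.$$
Finally $\Pi(z)/\Pi(\bar z)=e^{-2\pi iY}$ and $\Pi'/\Pi=-2\pi i\,\partial_zY$.
\end{proof}

\subsection{The column at fixed filling fractions}

\begin{lemma}\label{column}
Let $n/N\to n^*$. Under $\PP_n$, the values and derivatives of $Y-\E_nY$ converge, in law and in second moments, to those of the Gaussian field on $\HH$ with covariance $(G-G_\HH)/\pi$. Moreover $\E_{n+e_j}Y-\E_nY\to\omega_j$ locally uniformly.
\end{lemma}

\begin{proof}
For $g$ continuous on the closed trapezoid, let $\Psi_g(\sigma)=\E[\Phi(g)\mid\sigma]$. Restrict $\sigma$ to a band of width $o(N)$ about its limit, which has overwhelming probability. We claim that for $g\in C_c^\infty(\HH)$, raising $\sigma$ at a point $Ny$ changes
\begin{equation}\label{diff}
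\Psi_g-\iint g\,Y\,dt\,dx
\end{equation}
by $o(1/N)$, uniformly.

First let $g$ be a polynomial. The vacancies in the trapezoid form a uniform Gelfand--Tsetlin pattern. Averaging a symmetric polynomial in one row, given the next, yields a symmetric polynomial of no larger degree. So $\Psi_g/N$ is a polynomial of bounded degree in finitely many moments $N^{-1}\sum y_j^r$. It converges to $\iint gH_\mu$ whenever the vacancies converge to a density $\mu$, where $H_\mu$ is the corresponding limit shape. The moments of such $\mu$ fill a set with non-empty interior, so the coefficients of the polynomial converge.

Consequently the increment of $\Psi_g$ is $(\nu_y(g)+o(1))/N$, where $\nu_y(g)$ is the variational derivative of $\iint gH_\mu$ with respect to the last profile. By monotonicity the increment is a positive functional of $g$. So both statements extend to continuous $g$ by uniform approximation.

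For $g\in C_c^\infty(\HH)$ we can differentiate formula \eqref{action} at its simple critical point. This gives $\nu_y(g)=-\frac1\pi\iint g\,\im\frac1{z-y}$. It is also the limit of $N$ times the increment of $\iint gY$, which proves the claim.

For $0\le g\not\equiv0$ we have $\nu_y(g)\ge c>0$. So \eqref{dom} and Theorem \ref{thfixed} show that $N^{-1}\sum_x\sigma(x)$ has bounded variance. By \eqref{dom} again, \eqref{diff} has variance $o(1)$ for every $g\in C_c^\infty(\HH)$.

By Theorem \ref{thfixed}, the centred $\Phi(g)$ is asymptotically Gaussian with covariance $G/\pi$. Given $\sigma$, the variable $\Phi(g)-\Psi_g$ is asymptotically Gaussian with covariance $G_\HH/\pi$. Dividing characteristic functions and subtracting variances gives the first assertion for $\iint gY$. Since $Y$ is harmonic, its values and derivatives are of this form.

Finally, couple $\PP_n$ and $\PP_{n+e_j}$ monotonically. Their profiles differ by $O(N)$ elementary moves, so the mean of \eqref{diff} changes by $o(1)$. Now apply Proposition \ref{shift}.
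\end{proof}

\subsection{The theta function}

\begin{proof}[Proof of Theorem \ref{thfree}]
{\em Step 1: tightness.} Under $\PP^\lambda$ with bounded $\lambda$, w.o.p.\ $n=Nn^*+o(N)$. In this range, adding unit steps in Lemma \ref{column} gives
$$\E_n\partial Y-\E_{n'}\partial Y=(n-n')\cdot\partial\omega+o(|n-n'|).$$
No non-trivial complex combination of the $\partial\omega_j$ vanishes, because their periods are proportional to $Q$. Using Lemma \ref{toda} at finitely many points, we get $\Var^\lambda n_j\le C$ for large $N$.

These variances are second derivatives of $\log\E e^{\lambda\cdot n}$. So $n-\lfloor\E n\rfloor$ has bounded exponential moments of all orders. Along a subsequence it converges to a law $\varpi$ on $\mathbb Z^k$, and
$$\Theta(\lambda)=\sum_d\varpi(d)\,e^{\lambda\cdot d}$$
is entire. The assertion on the field now follows from Theorem \ref{thfixed} and Proposition \ref{shift}, by conditioning on $n$. It remains to identify $\varpi$.

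{\em Step 2: the limit of Lemma \ref{toda}.} Define $R$ and $\mathcal B$ by
$$G(z,w)=\frac1{2\pi}\log\frac{R(z)}{|z-w|}+o(1)\quad(w\to z),\qquad \mathcal B(z,\bar w)=-4\pi\,\partial_z\partial_{\bar w}G(z,w).$$
Then $\mathcal B(z,\bar z)=-\partial\bar\partial\log R$. The form $\mathcal B\,dz\,d\bar w$ is holomorphic in $(z,\bar w)$ and single valued on $L\times L$. For $\HH$ the corresponding radius is $2\im z$. So Lemma \ref{column} gives
$$\Var_nY\to\frac1{2\pi^2}\log\frac R{2\im z},\qquad
4\pi^2\Var_n\partial Y\to\frac1{4(\im z)^2}-\mathcal B(z,\bar z).$$
Let $\Omega_j$ be the multivalued holomorphic function with $\im\Omega_j=\pi\omega_j$. Condition on $n$ in Lemma \ref{toda} and pass to the limit:
$$\frac{\Theta(\lambda+2\pi i\omega)\,\Theta(\lambda-2\pi i\omega)}{\Theta(\lambda)^2}
=R^2\Big(\mathcal B(z,\bar z)-\sum_{i,j}\partial_i\partial_j\log\Theta(\lambda)\,\Omega_i'(z)\overline{\Omega_j'(z)}\Big).$$

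Both sides are real analytic in $z$, so we may polarize. Let $\mathcal E(z,\bar w)$ be the local holomorphic extension of $R(z)=\mathcal E(z,\bar z)$. It satisfies $\partial_z\partial_{\bar w}\log\mathcal E=-\mathcal B$. Put $\alpha=\Omega(z)-\overline{\Omega(w)}\in\mathbb C^k$. For $z,w$ near a base point and all $\lambda\in\mathbb C^k$,
\begin{equation}\label{fay}
\Theta(\lambda+\alpha)\,\Theta(\lambda-\alpha)=\mathcal E(z,\bar w)^2\,\mathcal F_\lambda(z,\bar w),
\end{equation}
where $\mathcal F_\lambda\,dz\,d\bar w$ is single valued on $L\times L$, and $\mathcal E$ does not depend on $\lambda$.

{\em Step 3: monodromy.} Continue \eqref{fay} in $z$ along a positive loop around $F_j$. By Green's formula,
$$\oint d\Omega=\pi Qe_j=:\beta,\qquad\oint\mathcal B(z,\bar w)\,dz=\overline{\Omega_j'(w)}.$$
So $\alpha$ becomes $\alpha+\beta$, while $\mathcal F_\lambda$ is unchanged. Put $\varrho(\lambda)=\Theta(\lambda+\beta)/\Theta(\lambda)$, and divide the continued identity by the original one:
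\begin{equation}\label{mono}
\frac{\varrho(\lambda+\alpha)}{\varrho(\lambda-\alpha-\beta)}=\frac{\tilde{\mathcal E}^2}{\mathcal E^2},
\end{equation}
where $\tilde{\mathcal E}^2$ is the continuation of $\mathcal E^2$.

The right side does not depend on $\lambda$. So the meromorphic function $\nabla\log\varrho$ is invariant under translation by $2\alpha+\beta$, for all $z,w$ near the base point. Differentiate in $z$. The vectors $\Omega'(z)$ span $\mathbb C^k$, so $\nabla\log\varrho$ is a constant vector $\xi$. The left side of \eqref{mono} is then $e^{\xi\cdot(2\alpha+\beta)}$. Applying $\partial_{\bar w}\log$ to \eqref{mono} gives
$$-2\,\xi\cdot\overline{\Omega'(w)}=-2\oint\mathcal B\,dz=-2\,\overline{\Omega_j'(w)}.$$
So $\xi=e_j$, that is,
$$\Theta(\lambda+\pi Qe_j)=c_j\,e^{\lambda_j}\,\Theta(\lambda),\qquad c_j>0.$$

Comparing coefficients, $\varpi(d+e_j)=c_j\,e^{-\pi(d+e_j)\cdot Qe_j}\,\varpi(d)$ for all $d$ and $j$. Hence $\varpi(d)$ is proportional to $\exp(-\frac\pi2(d-m)\cdot Q(d-m))$ for some $m\in\mathbb R^k$. Every subsequence has a further subsequence with a limit of this form, which proves the theorem.
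\end{proof}

\section{Conclusion}

The Bergman kernel and the theta function predicted by the matrix model do describe the fluctuations of tilings of polygons with holes. For example, if there is one hole and $L$ is conformally the annulus $1<|\zeta|<e^s$, the height of the hole has law proportional to $e^{-\pi^2(n-m_N)^2/s}$.

Several questions are left open. The centre $m_N$ is determined by $\E n$, but we have not computed it. We have not treated the higher terms of the expansion conjectured in \cite{Ey}, the weight $q^{\rm volume}$, or free filling fractions in polygons that are not regular.

\appendix

\section{Trapezoids and hexagons}

\subsection{Limit shapes}\label{apptrap}

Consider the trapezoid $0\le t\le T$, $0\le x\le a+t$, with vacancy density $\mu$ on its last column. We use the following facts \cite{Pe,DM,BG}. A point $(t,x)$ is liquid exactly when
$$\mathcal S(z)=\int\log(z-y)\,\mu(y)\,dy-\int_x^{x+T-t}\log(z-y)\,dy$$
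has a critical point $z\in\HH$. This point is then unique and simple, and
\begin{equation}\label{action}
z=x+(T-t)p,\qquad H_\mu=a+t-x-\tfrac1\pi\im\mathcal S(z).
\end{equation}
If the liquid region is not empty, $z$ maps it homeomorphically onto $\HH$. Letting $t\to T$ in $\mathcal S'(z)=0$, with particle density $\rho=1-\mu$, gives
\begin{equation}\label{slope}
\Big|\frac{1-p}p\Big|=\frac{T+a-x}x\,\exp\Big(\mathrm{p.v.}\!\int\frac{\rho(y)\,dy}{x-y}\Big).
\end{equation}
This applies on every column of a hexagon, since the paths to the left of the column fill a trapezoid.

\begin{lemma}\label{jets}
Near any given element of $\HH\times\mathbb C$, every pair $(p,p_x)$ occurs at a liquid point of a hexagon. The hexagon and the point can be chosen to depend analytically on the pair.
\end{lemma}

\begin{proof}
Every ellipse is inscribed in a hexagon with lattice directions, and $p$ is the slope of the complex tangent to the ellipse through $(t,x)$ \cite{CLP,KO}. With the centre as origin, this reads $(x-tp)^2=s^2(p-c)(p-\bar c)$, where $s>0$ and $c\in\HH$ parametrize the ellipse. Write $(t,x)=s^2(t_1,x_1)$ and $X=x_1-t_1p$. The equation and its derivative in $x$ become
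$$(p-c)(p-\bar c)=s^2X^2,\qquad2X(1-s^2t_1p_x)=(2p-c-\bar c)\,p_x.$$
At $s=0$ they have the non-degenerate solution $c=p$, $X=i\,p_x\im p$. Apply the implicit function theorem and fix a small $s$. The point is at distance $O(s^2)$ from the centre, so it is inside the ellipse.
\end{proof}

\subsection{Rigidity}

Let $m$ paths go from $0,\dots,m-1$ at time $0$ to $S,\dots,S+m-1$ at time $T$. At time $t$ they form the Hahn orthogonal polynomial ensemble \cite{Jo}, with weight
$$1\big/\big(x!\,(t+m-1-x)!\,(S+m-1-x)!\,(T-t-S+x)!\big).$$
Its Jacobi matrix $J$ has diagonal entries $b_i=A_i+C_i$ and off-diagonal entries $a_i=\sqrt{A_{i-1}C_i}$. Here, with $j=m-i$,
$$A_i=\frac{(T+m+j-1)(S+j-1)(t+j-1)}{(T+2j-1)(T+2j-2)},\qquad C_i=\frac{i\,(T-t+j)(T-S+j)}{(T+2j)(T+2j-1)}.$$
Let $\mathsf P$ be the projection on the first $m$ basis vectors, and $J_m=\mathsf PJ\mathsf P$.

\begin{lemma}\label{hexagon}
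Let $m,S,T-S,t,T-t$ be of order $N$, and let $q$ be the limit shape in lattice units. Then $\PP(|h(t,x)-q(t,x)|\ge r)\le e^{-r^{3/2}}$ for all $x$ and all $r\ge\log^4N$, when $N$ is large.
\end{lemma}

\begin{proof}
{\em Step 1.} The number $h(t,x)$ of particles at or above $x$ is a sum of independent Bernoulli variables \cite{HKPV}. Their means are the eigenvalues of $\mathsf P1_{>y}(J)\mathsf P$, for any $y\in(x-1,x)$. Let $J'$ be $J$ with $a_m$ replaced by $0$. Choose $y$ at distance at least $c/N$ from the spectra of $J$ and $J'$.

Following Newman \cite{Ne}, let $F(u)=\prod(u+2^i)^d$, over $N^{-2}\le2^i\le N^2$. The rational function $F(u)/(F(u)+F(-u))$ is within $2\cdot3^{-d}$ of $1_{u>0}$ on the spectra of $J-y$ and $J'-y$. Since $J-J'$ has rank $2$, its values at these two matrices differ by a matrix of rank $O(d\log N)$. So $\mathsf P1_{>y}(J)\mathsf P$ equals $1_{>y}(J_m)$ up to rank $O(d\log N)$ and norm $4\cdot3^{-d}$.

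Let $\mathcal N(y)$ be the number of eigenvalues of $J_m$ above $y$, and take $d=\lfloor cr/\log N\rfloor$. Then $|h-\mathcal N(y)|\ge r/2$ has probability at most $(CN3^{-d})^{r/4}\le e^{-r^{3/2}}$.

{\em Step 2.} We show that $\mathcal N(y)=q(t,y)+O(\log N)$. We have $b_i=Nb(\frac{i+1/2}N)+O(1)$ and $a_i^2=iN(\alpha(i/N)+O(1/N))$. Here $b$ and $\alpha>0$ are smooth rational functions of bounded degree. Put $a(s)=\sqrt{s\alpha(s)}$ and $d_i=Na(\frac{i+1/2}N)$. Then $a_i=\sqrt{d_{i-1}d_i}\,(1+O(i^{-2}))+O(1)$.

The $O(1)$ terms only shift eigenvalues by $O(1)$. After dropping them, $J_m-y$ is congruent to a matrix lying between the two tridiagonal matrices with off-diagonal entries $1$ and diagonal entries $-2v_i$, where
$$v_i=\frac{y-Nb(\frac{i+1/2}N)}{2d_i}\pm\frac C{(i+1)^2}.$$
Put $\varphi_i=\arccos v_i$, with $v_i$ truncated to $[-1,1]$. Since $v_i$ is algebraic in $i$, the indices split into $O(1)$ intervals on which $\varphi_i$ is monotone and stays in one of $[0,\frac1N]$, $[\frac1N,\pi-\frac1N]$, $[\pi-\frac1N,\pi]$. Cutting the matrix accordingly changes the number of positive eigenvalues by $O(1)$.

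On intervals of the first and third kinds this number is $\sum\varphi_i/\pi+O(1)$, by comparison with constant $\varphi$. On the others, Sturm's theorem reduces it to the number of sign changes of a solution of $f_{i+1}+f_{i-1}=2f_i\cos\varphi_i$. One step rotates $f_i-e^{-\mathrm i\varphi_i}f_{i-1}$ by $\varphi_i$. Updating $\varphi$ then changes its argument by at most $\int d\varphi/\sin\varphi$, without crossing the real axis. So the number is $\sum\varphi_i/\pi+O(\log N)$.

The terms $C/(i+1)^2$ change $\sum\varphi_i$ by $O(\log N)$. Up to the shift of $y$, we obtain
$$\mathcal N(y)=\frac N\pi\int_0^{m/N}\arccos\frac{y/N-b(s)}{2a(s)}\,ds+O(\log N).$$
By Step 1 the integral must be the limit shape. It is Lipschitz, so the shift of $y$ costs $O(1)$.
\end{proof}

\begin{lemma}\label{thin}
Let $S$ and $T-S$ be of order $N$, and $m=\lfloor\nu N\rfloor$ with $\nu$ small. W.o.p.\ all paths stay within $C\sqrt\nu N$ of the segment $x=tS/T$.
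\end{lemma}

\begin{proof}
This is automatic if $t$ or $T-t$ is at most $2m$. Otherwise $|b_i-tS/T|+a_i\le C\sqrt\nu N$ for $i\le2m$. Hence
$$\E\sum_j(x_j-tS/T)^{2m}=\mathrm{Tr}\,\mathsf P(J-tS/T)^{2m}\le m\,(3C\sqrt\nu N)^{2m},$$
and we apply Markov's inequality.
\end{proof}

\section{A compactness lemma}

\begin{lemma}\label{serrin}
Let $w_N$ be functions bounded by $1$ on triangular lattices of vanishing mesh in the unit disc. Suppose that for harmonic polynomials $P$ of degree at most $2$,
$$\max_A\,(\pm w_N-P)\le\max_{\partial A}\,(\pm w_N-P)+o(1),$$
uniformly in the vertex set $A$ and for bounded $P$. Then a subsequence converges locally uniformly to a harmonic function.
\end{lemma}

\begin{proof}
After a linear change of coordinates, ``harmonic'' has its usual meaning.

{\em Step 1.} The hypothesis extends to any $\phi$ harmonic near a fixed compact set containing $A$. Let $v\in A$ maximize $w_N-\phi_\epsilon$ on $A\cup\partial A$, where $\phi_\epsilon=\phi-\epsilon|\zeta|^2$. There is a harmonic quadratic $P$ with $P(v)=\phi_\epsilon(v)$ and $P\ge\phi_\epsilon+\frac\epsilon2|\zeta-v|^2$ on a disc about $v$ of fixed radius $2r$. Apply the hypothesis to $A\cap\{|\zeta-v|<r\}$. Its boundary points outside $\partial A$ lose $\epsilon r^2/2$, so the maximum is attained on $\partial A$ up to $o(1)$. Let $\epsilon\to0$.

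{\em Step 2.} We prove equicontinuity, following Serrin's planar argument \cite{Se}. Let $v_N$ tend to an interior point, taken as origin, and let $w_N(v_N)\to\alpha$. Put $m(r)=\liminf\min_{|\zeta|\le r}w_N$ and $\Lambda=\alpha-m(2r)$. We show that $m(r/8)\ge m(2r)+c\Lambda$. This implies $m(r)\to\alpha$ as $r\to0$, which suffices.

By the hypothesis with $P=0$, a lattice path on which $w_N\ge\alpha-o(1)$ joins $v_N$ to the boundary of $[-r,r]^2$. Say it first reaches the right side. Remove it from the rectangle $(\frac r4,\frac{3r}4)\times(-\frac{3r}2,\frac{3r}2)$. By planarity, no remaining component approaches both the top and the bottom. On a component that avoids the bottom, Step 1 gives
$$w_N-m(2r)\ge\Lambda\,\sin\frac{2\pi(\zeta_1-r/4)}r\;\frac{\sinh\big(2\pi(3r/2-\zeta_2)/r\big)}{\sinh6\pi}-o(1).$$
On the others use the reflected barrier. So $w_N-m(2r)\ge c\Lambda-o(1)$ on the disc $|\zeta-(\frac r2,0)|\le\frac r8$. A logarithmic barrier in the annulus $\frac r8<|\zeta-(\frac r2,0)|<r$ extends this bound, with a smaller $c$, to $|\zeta|\le r/8$.

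{\em Step 3.} By Arzel\`a--Ascoli a subsequence converges. By Step 1 the limit satisfies the comparison principle with harmonic functions on discs, so it is harmonic.
\end{proof}

\end{document}
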